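\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\newcommand{\Ot}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\En}{\mathcal E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Iterative Refinement for Schatten-norm Regression:\\ Minimizing Matrix Norms in $n^{1/3}$ Iterations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give faster algorithms for finding a matrix of least Schatten $p$-norm in a $d$-dimensional affine space of $n\times n$ matrices. For each fixed $p\in(1,\infty)$ we reach high accuracy in $\Ot(n^{\frac{|p-2|}{2p+|p-2|}})\le\Ot(n^{1/3})$ iterations, each a weighted least-squares problem. For $p>2$, the number $n$ can be replaced by $\min\{n,d\}$.

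Minimizing the spectral norm or the nuclear norm is a semidefinite program. We solve both to relative error $\eps$ in $\Ot(n^{1/3}/\eps)$ iterations. Interior point methods and smoothing both need about $\sqrt n$ iterations, even for constant $\eps$. For fixed $p>2$ and $d\ge n^{1/3}$, inverse maintenance brings our total running time down to the standard cost of setting up one weighted least-squares problem, up to logarithmic factors.

We build on the iterative refinement scheme of Adil, Kyng, Peng and Sachdeva for $\ell_p$-norms of vectors. The main new ingredient is a width-reduction method for matrices that do not commute. It stores its weights as a chain of nested subspaces, and enlarges these subspaces at randomly chosen thresholds.
\end{abstract}

\section{Introduction}

Many convex programs are solved through a sequence of reweighted least-squares problems, and the length of this sequence governs the cost. Interior point methods need about $\sqrt n$ steps, both for linear programs with $n$ constraints and for semidefinite programs on $n\times n$ matrices~\cite{NN94}. Minimizing the norm of a \emph{vector} over an affine space has turned out to be easier. Width reduction approximates the minimum $\ell_\infty$-norm in $n^{1/3}\mathrm{poly}(1/\eps)$ steps~\cite{CKMST11,CMMP13}. Adil, Kyng, Peng and Sachdeva~\cite{AKPS19} then showed that a crude solver for $\ell_p$-norms can be iterated to high accuracy, and obtained $\Ot(n^{1/3}\log(1/\eps))$ steps for every fixed $p\in(1,\infty)$.

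These methods give each coordinate its own weight. They do not apply when the quantity being measured is the spectrum of a matrix. Let $B,A_1,\dots,A_d$ be real symmetric $n\times n$ matrices, with the $A_i$ linearly independent, and let $\cS$ be the span of the $A_i$. \emph{Schatten-norm regression} is the problem
\begin{equation}\label{eq:main}\tag{*}
\OPT=\min_{X\in B+\cS}\|X\|_p,
\end{equation}
where $\|X\|_p$ is the $\ell_p$-norm of the eigenvalues of $X$. For $p=\infty$ this is the classical problem of minimizing the spectral norm of a matrix that depends affinely on design variables~\cite{Nes07,XB04}. For $p=1$ it is nuclear norm minimization~\cite{RFP10}. Diagonal matrices give $\ell_p$-regression.

For rational $p$, problem~\eqref{eq:main} can be written as a semidefinite program~\cite{BN01}, and interior point methods solve it in $\Ot(\sqrt n\log(1/\eps))$ iterations. For $p=\infty$, smoothing takes $\Ot(\sqrt n/\eps)$ iterations~\cite{Nes07}. Cutting plane methods take $\Ot(d\log(1/\eps))$. To our knowledge it has been open whether the $n^{1/3}$ bounds for vectors have any counterpart for matrices, even for approximating the spectral norm within a constant factor. We show that they do.

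\subsection{Contributions}

An \emph{iteration} forms and solves the normal equations of a problem $\min\|W^{1/2}X\|_F$ over an affine space, for a weight matrix $W\succ0$. It may also diagonalize a few $n\times n$ matrices. A Newton step for a semidefinite program does the same kind of work.\footnote{$\Ot$ hides powers of $\log n$, $\log p$, $\log\frac1{p-1}$ and $\log\log\frac1\eps$. For $3/2<p<3$ it also hides a constant depending on $p$. When $p\in\{1,\infty\}$ it hides powers of $\log(n/\eps)$. All our algorithms are randomized and succeed with probability $1-1/n$.}

\paragraph{Iterative Refinement for Schatten Norms.}
Around any matrix $X$, we show that $\|X+\Delta\|_p^p$ behaves like a linear function of $\Delta$ plus $\tr(|X|^{p-2}\Delta^2)+\|\Delta\|_p^p$. A crude solver for this local problem therefore gives geometric convergence (Theorem~\ref{thm:refine}).

\paragraph{Improved Iteration Count.}
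Our main result matches, for arbitrary symmetric matrices, the exponents obtained for vectors in~\cite{AKPS19} and, when $p>2$, in~\cite{JLS22}.

\begin{theorem}\label{thm:main}
Given $\eps\in(0,1/2)$, we can find $X\in B+\cS$ with $\|X\|_p\le(1+\eps)\OPT$ in
\[
\Ot\Big(p\,\min\{n,d\}^{\frac{p-2}{3p-2}}\log\tfrac1\eps\Big)\ \text{iterations if } 2<p<\infty,\qquad
\Ot\Big(\tfrac1{p-1}\,n^{\frac{2-p}{2+p}}\log\tfrac1\eps\Big)\ \text{if } 1<p<2.
\]
\end{theorem}

\paragraph{Spectral and Nuclear Norms.}
The dependence on $p$ is mild enough to reach both endpoints.

\begin{theorem}\label{thm:ends}
A $(1+\eps)$-approximate solution of~\eqref{eq:main} can be found in $\Ot(\min\{n,d\}^{1/3}/\eps)$ iterations for $p=\infty$, and in $\Ot(n^{1/3}/\eps)$ iterations for $p=1$.
\end{theorem}

The bounds do not depend on the conditioning of the $A_i$. As a consequence, a linear matrix inequality that has a solution of condition number $\kappa$ can be solved in $\Ot(\kappa\min\{n,d\}^{1/3})$ iterations (Corollary~\ref{cor:lmi}).

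\paragraph{Faster Running Time.}
Let $\omega\in[7/3,3)$ be any exponent at which matrices can be multiplied; $\omega=2.372$ is admissible~\cite{ADV25}. Setting up the normal equations for one weight matrix in the standard way costs $O(dn^\omega+n^2d^{\omega-1})$. For fixed $p>2$ we solve~\eqref{eq:main} to high accuracy in time
\[
\Ot\big(dn^\omega+n^2d^{\omega-1}+n^{\omega+1/3}\big),
\]
and for $p=\infty$ in $1/\eps$ times this bound (Theorem~\ref{thm:time}). For $d=n$ and constant $\eps$, the time for the spectral norm drops from $\Ot(n^{3.5})$~\cite{Nes07,JKLPS20} to $O(n^{3.38})$.

\paragraph{Limitations.}
We do not improve on $\sqrt n$ for solving general semidefinite programs to high accuracy. For $p=\infty$ our factor $1/\eps$ is worse than the $\eps^{-2/3}$ known for diagonal matrices~\cite{EV19,CJJ20}. We work with exact real arithmetic and exact eigendecompositions, and do not analyze bit complexity.

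\subsection{Comparison to Previous Works}

\paragraph{Regression with Vector Norms.}
Our outer loop is the refinement scheme of~\cite{AKPS19}. The scalar estimates with good dependence on $p$ follow~\cite{APS19}, and the warm start by doubling $p$ follows~\cite{AS20}. Our inner loop keeps the two-step structure of width reduction~\cite{CKMST11,AKPS19}, with weights that only increase, as in~\cite{EV19}. Ball acceleration gives another route to the exponent $1/3$ for vectors~\cite{CJJ20}, and Jambulapati, Liu and Sidford~\cite{JLS22} used overestimates of Lewis weights to replace $n$ by $d$. The closest extension we know is that of Manoj and Patel~\cite{MP26} to $\ell_p$-sums of Euclidean norms. There the blocks are fixed in advance, and each still receives a scalar weight.

\paragraph{Semidefinite Programming.}
The fastest interior point methods run in time $\Ot(\sqrt n(dn^2+d^\omega+n^\omega))$~\cite{JKLPS20} and $\Ot(\sqrt n(d^2+n^4)+d^\omega+n^{2\omega})$~\cite{HJSTZ22}. They make iterations cheaper through low-rank updates, but still take $\sqrt n$ of them. Matrix multiplicative weights~\cite{AK07} has an iteration count that depends on the width of the instance. Reweighted least squares for Schatten norms has been studied for low-rank recovery, with convergence rates under structural assumptions on the measurements~\cite{FRW11,KS18}. We need no such assumption.

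\paragraph{Noncommutative Tools.}
Our local approximation relies on a theorem of Hein\"avaara~\cite{Hei25}. We also use the pinching inequality~\cite{Hay02} and Lieb's concavity theorem in the form given by Tropp~\cite{Tro11}. Our nested subspaces resemble Cuculescu's projections~\cite{Cuc71}, which play the role of stopping times for noncommutative martingales. The existence of Lewis-type weights for subspaces of Schatten classes goes back to Tomczak-Jaegermann~\cite{TJ80}. What we need, and prove, is that overestimates can be computed in $O(\log n)$ iterations.

\section{Technical Overview}

\paragraph{Iterative Refinement.}
After refinement, the task is the following. An affine space contains a matrix for which both a given quadratic form and the Schatten norm are small, and we must find another such matrix. We may lose polylogarithmic factors. This slack is essential, since our handling of noncommutativity loses such factors.

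\paragraph{Why Width Reduction Does Not Carry Over.}
For vectors, the method of~\cite{AKPS19} averages least-squares solutions $\Delta_1,\Delta_2,\dots$, with weights that grow like $(\sum_t|\Delta_t|)^{p-2}$. A solution of large norm is discarded, and its large coordinates are penalized. Few solutions are discarded, because each penalty raises the least-squares optimum and no other step lowers it.

This last point fails for matrices. The map $x\mapsto x^{p-2}$ is not operator monotone for $p>3$, so adding $|\Delta_t|$ to the sum can decrease the weights in some directions. Moreover, the eigenvectors of $\Delta_t$ are unrelated to those of the current weights.

\paragraph{Flags and Random Promotion.}
We split $\mathbb R^n$ into $O(\log n)$ orthogonal \emph{levels}, and let the weight be a scalar on each level, doubling from one level to the next. We only look at the diagonal blocks of $\Delta_t^2$ with respect to the levels. By the pinching inequality, this costs a logarithmic factor. Inside a level every subspace commutes with the weight, so we can \emph{promote} the top eigenspace of the block to the next level. This increases the weight in the semidefinite order. The subspaces ever promoted out of a given level are mutually orthogonal, so their projections sum to at most $I$.

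It remains to control the eigenvalues that are too small to trigger a promotion, since these can add up over time. We draw the threshold at random, so that the expected promotion dominates the whole block. A matrix martingale bound then transfers the estimate from the promotions to the average of the $\Delta_t$.

\paragraph{Inverse Maintenance.}
Random thresholds also make the updates lazy. A low threshold is rare, and a high threshold promotes few dimensions. So most iterations change the weight by a matrix of very small rank.

\section{Preliminaries}

Matrices are real and symmetric unless stated otherwise, and $\ip XY=\tr(XY)$. We assume $B\notin\cS$, since otherwise one least-squares solve finds the optimum. Until Section~\ref{sec:other} we take $2<p<\infty$ and write
\[
s=\frac p{p-2},\qquad \theta=\frac{p-2}{3p-2},\qquad \psi(x)=|x|^{p-2}x,\qquad f(X)=\|X\|_p^p .
\]
The gradient of $f$ is $p\,\psi(X)$. For $W\succeq0$, the \emph{energy} of $Z$ is $\En_W(Z)=\tr(WZ^2)=\|W^{1/2}Z\|_F^2$. On $\cS$ this quadratic form has the $d\times d$ Gram matrix $H(W)_{ik}=\tr(WA_iA_k)$. Minimizing $\En_W$ over a hyperplane of $\cS$ takes one linear solve with $H(W)$. H\"older's inequality gives
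\begin{equation}\label{eq:holder}
\En_W(Z)\le\|W\|_s\|Z\|_p^2 .
\end{equation}
The next two lemmas are standard, and are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:pinch}
\begin{enumerate}
\item If $-Y\preceq Z\preceq Y$, then $\|Z\|_p\le\|Y\|_p$.
\item Let $E_0,\dots,E_{J-1}$ be mutually orthogonal projections with sum $I$. Put $L_j=(E_jZ^2E_j)^{1/2}$ and $L=\sum_jL_j$. Then $\pm Z\preceq\sqrt J\,L$ and $\|L\|_p\le\|Z\|_p$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:comp}
Let $\Pi_1,\dots,\Pi_T$ be an adapted sequence of random orthogonal projections on $\mathbb R^n$, and let $\bar\Pi_t$ be the expectation of $\Pi_t$ given the past. With probability at least $1-\delta$,
\[
\textstyle\sum_t\bar\Pi_t\preceq2\sum_t\Pi_t+2\ln(n/\delta)\,I .
\]
\end{lemma}

We also use the fact that two-dimensional subspaces of a Schatten class embed isometrically in $L_p$.

\begin{theorem}[Hein\"avaara~\cite{Hei25}]\label{thm:hei}
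For Hermitian matrices $X,\Delta$ and $p>0$, there is a positive measure $\mu$ on $\mathbb R^2$ such that $\|aX+b\Delta\|_p^p=\int|ax+b\delta|^p\,d\mu(x,\delta)$ for all real $a,b$.
\end{theorem}

\section{Main Iterative Algorithm}

This section reduces~\eqref{eq:main} to the following problem.

\begin{definition}[Residual problem]
An instance consists of a matrix $W_0\succeq0$ and an affine hyperplane $\cA$ of $\cS$. An \emph{$\alpha$-solution} is a matrix $Z\in\cA$ with $\En_{W_0}(Z)\le\alpha$ and $\|Z\|_p\le\alpha$. The instance is \emph{feasible} if it has a $1$-solution. An \emph{$\alpha$-solver}, for $\alpha\ge1$, returns an $\alpha$-solution of any feasible instance with probability at least $1/2$.
\end{definition}

\begin{theorem}[Iterative refinement]\label{thm:refine}
Given $X\in B+\cS$ with $f(X)\le4n^3\OPT^p$, Algorithm~\ref{alg:outer} makes $\Ot(p\alpha^2\log\frac1\eps)$ calls to an $\alpha$-solver. With high probability its output satisfies $f(X)\le(1+\eps)\OPT^p$.
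\end{theorem}

\begin{algorithm}[ht]
\caption{Refinement}\label{alg:outer}
\begin{algorithmic}[1]
\State $\eta\gets(64p\alpha)^{-p/(p-1)}$,\quad $k\gets\lceil\log_2(4n^3/\eps)\rceil$,\quad $\nu\gets f(X)/2$
\For{$k$ stages}
\For{$\Theta(\eta^{-1}+\log(npk))$ trials}
\State $G\gets p\,\psi(X)$; \textbf{if} $G\perp\cS$ \textbf{then return} $X$
\State $W_0\gets p\,\nu^{2/p-1}|X|^{p-2}$,\quad $\cA\gets\{Z\in\cS:\ip GZ=-\nu^{1-1/p}/2\}$
\State call the solver on $(W_0,\cA)$
\State if it returns $Z$, replace $X$ by $X+2\eta\nu^{1/p}Z$, provided this decreases $f$
\EndFor
\State $\nu\gets\nu/2$
\EndFor
\State \Return $X$
\end{algorithmic}
\end{algorithm}

The proof rests on a matrix version of the local approximation lemma of~\cite{AKPS19}. Write
\[
\mathcal D_X(\Delta)=f(X+\Delta)-f(X)-p\ip{\psi(X)}\Delta,\qquad \Lambda_X(\Delta)=\tr(|X|^{p-2}\Delta^2).
\]

\begin{lemma}\label{lem:local}
For all $X$ and $\Delta$,
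\[
\max\Big\{\frac p4\Lambda_X(\Delta),\ 2^{1-p}\|\Delta\|_p^p\Big\}\le\mathcal D_X(\Delta)\le4p^2\Lambda_X(\Delta)+(2p)^p\|\Delta\|_p^p .
\]
\end{lemma}

\begin{proof}
We use the following scalar inequalities, proved in Appendix~\ref{app}. For real $a\ne b$, $x$ and $\delta$,
\begin{gather}
\tfrac12\big(|a|^{p-2}+|b|^{p-2}\big)\le\frac{\psi(a)-\psi(b)}{a-b}\le(p-1)\big(|a|^{p-2}+|b|^{p-2}\big),\label{eq:dd}\\
2^{1-p}|\delta|^p\le|x+\delta|^p-|x|^p-p\psi(x)\delta\le2p(p-1)|x|^{p-2}\delta^2+(2p)^p|\delta|^p.\label{eq:scalar}
\end{gather}
Let $\varphi(t)=f(X+t\Delta)$, and take $\mu$ from Theorem~\ref{thm:hei}. Both coordinates lie in $L_p(\mu)$, so we may differentiate twice under the integral. In particular $\varphi''(0)=p(p-1)\int|x|^{p-2}\delta^2d\mu$. Integrating~\eqref{eq:scalar} gives
\begin{equation}\label{eq:integrated}
2^{1-p}\|\Delta\|_p^p\le\mathcal D_X(\Delta)\le2\varphi''(0)+(2p)^p\|\Delta\|_p^p .
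\end{equation}

Fix $t>0$. Let $(a_i,u_i)$ and $(b_j,v_j)$ be the eigenpairs of $X+t\Delta$ and of $X$. Since $t\,u_i^\top\Delta v_j=(a_i-b_j)u_i^\top v_j$,
\[
\varphi'(t)-\varphi'(0)=p\ip{\psi(X+t\Delta)-\psi(X)}\Delta=pt\sum_{a_i\ne b_j}\frac{\psi(a_i)-\psi(b_j)}{a_i-b_j}\,(u_i^\top\Delta v_j)^2 ,
\]
and $u_i^\top\Delta v_j=0$ for the omitted pairs. We have $\sum_{i,j}|b_j|^{p-2}(u_i^\top\Delta v_j)^2=\Lambda_X(\Delta)$, and the same sum with $a_i$ in place of $b_j$ is $\Lambda_{X+t\Delta}(\Delta)$. So~\eqref{eq:dd} yields
\[
\tfrac p2\,t\,\Lambda_X(\Delta)\le\varphi'(t)-\varphi'(0)\le p(p-1)\,t\,\big(\Lambda_X(\Delta)+\Lambda_{X+t\Delta}(\Delta)\big).
\]
Integrating the left inequality over $[0,1]$ gives $\mathcal D_X(\Delta)\ge\frac p4\Lambda_X(\Delta)$. Dividing the right one by $t$ and letting $t\to0$ gives $\varphi''(0)\le2p^2\Lambda_X(\Delta)$. Together with~\eqref{eq:integrated}, this proves the lemma.
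\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:refine}]
Let $\gamma=f(X)-\OPT^p$ be the current gap. If $G\perp\cS$ then $X$ is optimal, so assume otherwise.

Suppose $\gamma\ge\nu$. We first check that the residual instance is feasible. Let $X+\Delta^*$ be optimal. Then $-\ip G{\Delta^*}=\gamma+\mathcal D_X(\Delta^*)$. Put $t=\nu/(\gamma+\mathcal D_X(\Delta^*))\le1$, so that $\ip G{t\Delta^*}=-\nu$ and $t\,\mathcal D_X(\Delta^*)\le\nu$. The lower bounds of Lemma~\ref{lem:local} give
\[
\Lambda_X(t\Delta^*)\le4\nu/p,\qquad\|t\Delta^*\|_p^p\le2^{p-1}\nu .
\]
Hence $t\Delta^*/(2\nu^{1/p})$ is a $1$-solution.

Now let $Z$ be an $\alpha$-solution and $\Delta=2\nu^{1/p}Z$. Then $\ip G\Delta=-\nu$, $\Lambda_X(\Delta)\le4\alpha\nu/p$ and $\|\Delta\|_p\le2\alpha\nu^{1/p}$. By the upper bound of Lemma~\ref{lem:local},
\[
f(X+\eta\Delta)-f(X)\le-\eta\nu+16p\alpha\eta^2\nu+(4p\alpha\eta)^p\nu\le-\eta\nu\big(1-\tfrac14-16^{-p}\big)\le-\eta\nu/2 .
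\]

Assume a stage starts with $\gamma\le2\nu$, as the first one does. While $\gamma\ge\nu$, each trial lowers $\gamma$ by $\eta\nu/2$ with conditional probability at least $1/2$, and no trial raises it. By a Chernoff bound, the stage ends with $\gamma\le\nu$ except with probability $(npk)^{-3}$. After $k$ stages, $\gamma\le2^{-k}\cdot4n^3\OPT^p\le\eps\OPT^p$. Finally $\eta^{-1}=O(p\alpha^2)$, because $p^{1/(p-1)}\le2$.
\end{proof}

\section{Solving the Residual Problem}\label{sec:res}

Our solver needs a quadratic form that dominates the Schatten norm on $\cS$.

\begin{definition}[Rounding]
Let $1\le D\le n$ and $\beta\ge1$. A matrix $R\succeq0$ is a \emph{$(D,\beta)$-rounding} if $\|R\|_s\le\beta D^{1/s}$ and $\|Z\|_p^2\le\En_R(Z)$ for all $Z\in\cS$.
\end{definition}

The identity is an $(n,1)$-rounding.

\begin{theorem}\label{thm:solver}
Given a $(D,\beta)$-rounding, Algorithm~\ref{alg:inner} runs for $O(\beta D^\theta)$ iterations. It is an $\alpha$-solver with $\alpha=O(2^{s/2}\beta\log^{5/2}(\beta n))$.
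\end{theorem}

Section~\ref{sec:flags} introduces flags and uses them to compute roundings with $D=d$. Section~\ref{sec:alg} states and analyzes the algorithm. Section~\ref{sec:proofmain} proves Theorem~\ref{thm:main} for $p>2$.

\subsection{Flags}\label{sec:flags}

Fix $D$. For $j\ge0$ define
\[
r_j=2^j(D/n)^{1/s},\qquad w_j=r_j^{1/(p-2)},\qquad\text{so that}\qquad r_j^s=r_jw_j^2=w_j^p=2^{js}D/n .
\]

\begin{definition}[Flag]
A \emph{flag} is a sequence $E_0,E_1,\dots$ of mutually orthogonal projections with sum $I$. We call $E_j$ its \emph{level} $j$. Its \emph{weight} and \emph{potential} are
\[
F=\sum_jr_jE_j,\qquad\Phi=\tr F^s=\sum_jw_j^p\rank E_j .
\]
To \emph{promote} a projection $\Pi\preceq E_j$ is to subtract it from $E_j$ and add it to $E_{j+1}$.
\end{definition}

The trivial flag, with $E_0=I$, has $\Phi=D$. A promotion adds $r_j\Pi$ to $F$ and $(2^s-1)w_j^p\rank\Pi$ to $\Phi$. Under promotions, each projection $V_j=\sum_{i\ge j}E_i$ can only grow.

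\begin{lemma}\label{lem:lewis}
If $d\le n$, a $(d,O(\log^2n))$-rounding can be computed by inverting $O(\log n)$ matrices of the form $H(W)$.
\end{lemma}

\begin{proof}
For $F\succ0$ let $\Sigma(F)=\sum_{i,k}(H(F)^{-1})_{ik}A_iA_k$. Equivalently, $\Sigma(F)=\sum_kB_k^2$ for any basis $B_1,\dots,B_d$ of $\cS$ that is orthonormal for $\En_F$. It has three properties.
\begin{enumerate}
\item[(a)] $\tr(F\,\Sigma(F))=\sum_k\En_F(B_k)=d$.
\item[(b)] $Z^2\preceq\En_F(Z)\,\Sigma(F)$ for $Z\in\cS$. Indeed, if $Z=\sum_kc_kB_k$, then $\|Zv\|^2\le\sum_kc_k^2\cdot\sum_k\|B_kv\|^2$.
\item[(c)] If $F\preceq F'$ then $\Sigma(F')\preceq\Sigma(F)$. Indeed, $H(F)\preceq H(F')$, and $v^\top\Sigma(F)v$ is the inner product of $H(F)^{-1}$ with the Gram matrix of the vectors $A_iv$.
\end{enumerate}

Take $D=d$ and start from the trivial flag. In round $j=0,1,\dots$, compute $\Sigma(F)$ for the current weight $F$. Promote the spectral projection of $E_j\Sigma(F)E_j$ for the eigenvalues above $w_j^2$, and let $k_j$ be its rank. Stop when $k_j=0$.

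By (a), $k_jw_j^p=k_jr_jw_j^2\le d$. Since $w_j^p\ge2^jd/n$, the final flag has $J\le\log_2n+2$ levels. Its potential is at most $d+\sum_jk_jw_{j+1}^p\le(1+2^sJ)d$. Level $j$ does not change after round $j$, and $F$ only grows. So by (c), the final flag satisfies $E_j\Sigma(F)E_j\preceq w_j^2E_j$ for every $j$.

Let $Z\in\cS$ have $\En_F(Z)=1$, and put $L_j=(E_jZ^2E_j)^{1/2}$. By (b), the eigenvalues of $L_j$ are at most $w_j$. Therefore
\[
\Big\|\sum_jL_j\Big\|_p^p=\sum_j\tr L_j^p\le\sum_jw_j^{p-2}\tr L_j^2=\En_F(Z)=1 .
\]
Lemma~\ref{lem:pinch} gives $\|Z\|_p^2\le J$. So $R=JF$ dominates the norm, and $\|R\|_s\le J(1+2^sJ)^{1/s}d^{1/s}\le2J(1+J)d^{1/s}$.
\end{proof}

\subsection{The Algorithm}\label{sec:alg}

It is convenient to rescale the instance, multiplying $\cA$ by $D^{1/p}$ and $W_0$ by $D^{1/s}$. Feasibility now means that some $Z^*\in\cA$ has
\begin{equation}\label{eq:promise}
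\En_{W_0}(Z^*)\le D,\qquad\|Z^*\|_p^p\le D .
\end{equation}
Algorithm~\ref{alg:inner} works with the rescaled instance. Its output is divided by $D^{1/p}$ at the end.

\begin{algorithm}[ht]
\caption{Width reduction with flags}\label{alg:inner}
\begin{algorithmic}[1]
\State $T\gets\max\{8,\lceil D^\theta\rceil\}$,\quad $\sigma\gets D^{1/p}T^{1-1/p}$,\quad $K\gets2^{(s+3)/2}$,\quad $\Psi_{\max}\gets2(\beta+3)D$
\State start with the trivial flag, $P\gets0$, $t\gets0$
\While{$t<T$}
\State $W\gets W_0+R+F+P$,\quad $\Delta\gets\arg\min_{Z\in\cA}\En_W(Z)$
\State \textbf{if} $\En_W(\Delta)>\Psi_{\max}$ \textbf{then} stop without output\label{line:abort}
\If{$\|\Delta\|_p>\sigma$}\Comment{penalty step}
\State $P\gets P+M$, where $M=(|\Delta|/\|\Delta\|_p)^{p-2}$\label{line:pen}
\Else\Comment{averaging step}
\State $t\gets t+1$,\quad $\Delta_t\gets\Delta$,\quad $L_{j,t}\gets(E_j\Delta^2E_j)^{1/2}$ for all $j$
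\State draw $\rho_t$ uniformly from $\{1,\dots,T\}$
\State $\Pi_{j,t}\gets$ the spectral projection of $L_{j,t}$ for $[K\rho_tw_j,\infty)$, for all $j$
\State promote all the $\Pi_{j,t}$ simultaneously
\EndIf
\EndWhile
\State \Return $\bar\Delta=\frac1T\sum_t\Delta_t$
\end{algorithmic}
\end{algorithm}

The analysis uses only the following about a penalty step:
\begin{equation}\label{eq:penalty}
M\succeq0,\qquad\|M\|_s=1,\qquad\En_M(\Delta)\ge\lambda^2,\qquad\text{for a fixed }\lambda\text{ with }\lambda^2\ge8D^{2/p}.
\end{equation}
Line~\ref{line:pen} satisfies this with $\lambda=\sigma$, because $\En_M(\Delta)=\|\Delta\|_p^2$ and $T^{2-2/p}\ge T\ge8$.

\subsubsection*{Analysis of Potentials}

We track the flag potential $\Phi$, the number $N$ of penalty steps so far, and the minimum energy $\Psi(W)=\min_{Z\in\cA}\En_W(Z)$.

\begin{lemma}\label{lem:increase}
Let $\Delta$ attain $\Psi(W)$, and let $M\succeq0$ satisfy $\En_M\le\En_W$ on $\cS$. Then $\Psi(W+M)\ge\Psi(W)+\frac12\En_M(\Delta)$.
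\end{lemma}

\begin{proof}
Let $\Delta+Z\in\cA$, so that $Z\in\cS$. By optimality of $\Delta$, we have $\En_W(\Delta+Z)=\Psi(W)+\En_W(Z)$. Hence
\[
\En_{W+M}(\Delta+Z)\ge\Psi(W)+\En_M(Z)+\En_M(\Delta+Z)\ge\Psi(W)+\tfrac12\En_M(\Delta).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:potentials}
A penalty step raises $\Psi$ by at least $\lambda^2/2$. The $t$-th averaging step raises it by at least $2^{s+2}\rho_t^2\sum_jw_j^p\rank\Pi_{j,t}$. If the instance is feasible, then at all times $\Psi\le\Psi_{\max}$ and $\Phi\le D+\Psi_{\max}/4$.
\end{lemma}

\begin{proof}
In a penalty step, \eqref{eq:holder} gives $\En_M(Z)\le\|Z\|_p^2\le\En_R(Z)\le\En_W(Z)$ for $Z\in\cS$. So Lemma~\ref{lem:increase} applies, and the first claim follows from~\eqref{eq:penalty}.

An averaging step adds $M=\sum_jr_j\Pi_{j,t}\preceq F\preceq W$ to the weight. Since $\Pi_{j,t}\preceq E_j$,
\[
\En_M(\Delta)=\sum_jr_j\tr(\Pi_{j,t}L_{j,t}^2)\ge K^2\rho_t^2\sum_jw_j^p\rank\Pi_{j,t}.
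\]
Lemma~\ref{lem:increase} gives the second claim. In particular, this step raises $\Psi$ by at least four times the increase in $\Phi$. Summing over all steps, and using $\lambda^2/2\ge4D^{2/p}$, we get
\begin{equation}\label{eq:lower}
(\Phi-D)+ND^{2/p}\le\Psi/4 .
\end{equation}

For an upper bound on $\Psi$, evaluate the energy at the matrix $Z^*$ of~\eqref{eq:promise}. We use~\eqref{eq:holder}, the bound $\|P\|_s\le N$, and Young's inequality $\Phi^{1/s}D^{2/p}\le\Phi+D$:
\[
\Psi\le D+\big(\beta D^{1/s}+\Phi^{1/s}+N\big)D^{2/p}\le(\beta+2)D+\Phi+ND^{2/p}\le(\beta+3)D+\Psi/4 .
\]
Thus $\Psi\le\Psi_{\max}$, and~\eqref{eq:lower} then bounds $\Phi$.
\end{proof}

The next lemma is where the random thresholds are used.

\begin{lemma}\label{lem:average}
If the instance is feasible, then with probability at least $1/2$,
\[
\|\bar\Delta\|_p=O\big(K\beta\log^{5/2}(\beta n)\big)\,D^{1/p}.
\]
\end{lemma}

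\begin{proof}
By Lemma~\ref{lem:potentials} the algorithm does not stop at line~\ref{line:abort}, and $\Phi=O(\beta D)$ throughout. A nonempty level $j$ has $2^jD/n\le w_j^p\le\Phi$. So only the levels $j<J$ are ever used, for a fixed $J=O(\log(\beta n))$. Applying Lemma~\ref{lem:pinch} at each averaging step gives $\pm\bar\Delta\preceq\sqrt J\sum_jY_j$, where $Y_j=\frac1T\sum_tL_{j,t}$. Therefore
\begin{equation}\label{eq:levels}
\|\bar\Delta\|_p\le\sqrt J\,\sum_{j<J}\|Y_j\|_p .
\end{equation}

Fix $j$. Let $E_{j,t}$ be level $j$ just before the $t$-th promotion. Let $\bar\Pi_{j,t}$ be the expectation of $\Pi_{j,t}$ over $\rho_t$. An eigenvector of $L_{j,t}$ with eigenvalue $Kw_ju$ is promoted with probability $\min\{\lfloor u\rfloor,T\}/T$. When $u\le T$, this is at least $(u-1)/T$. Comparing eigenvalues, we obtain
\begin{equation}\label{eq:split}
\frac{L_{j,t}}T\preceq Kw_j\Big(\bar\Pi_{j,t}+\frac{E_{j,t}}T\Big)+O_{j,t},
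\end{equation}
where $O_{j,t}$ is the part of $L_{j,t}/T$ on the eigenvectors with $u>T$. Those eigenvectors are promoted whatever $\rho_t$ is, so the range of $O_{j,t}$ lies in that of $\Pi_{j,t}$.

The projections $\Pi_{j,1},\dots,\Pi_{j,T}$ are mutually orthogonal. Indeed, when $\Pi_{j,t}$ is chosen it lies in level $j$, while all the earlier ones lie in $V_{j+1}$. This has two consequences.

First, the matrices $O_{j,t}$ have orthogonal ranges. By Lemma~\ref{lem:pinch}, $\|L_{j,t}\|_p\le\|\Delta_t\|_p\le\sigma$. So
\[
\Big\|\sum_tO_{j,t}\Big\|_p^p=\sum_t\|O_{j,t}\|_p^p\le T(\sigma/T)^p=D .
\]

Second, $\sum_t\Pi_{j,t}\preceq I$. By Lemma~\ref{lem:comp}, with probability at least $1-1/(2J)$ the matrix $\sum_t\bar\Pi_{j,t}$ has spectral norm at most $2+2\ln(2Jn)$. Now let $V_j$ denote its value in the final flag. Since $V_j$ only grows, $\bar\Pi_{j,t}\preceq E_{j,t}\preceq V_j$ for all $t$. Hence
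\[
\sum_t\Big(\bar\Pi_{j,t}+\frac{E_{j,t}}T\Big)\preceq\big(3+2\ln(2Jn)\big)V_j,\qquad\text{and}\qquad\|w_jV_j\|_p^p=w_j^p\rank V_j\le\Phi .
\]

Summing~\eqref{eq:split} over $t$ gives $\|Y_j\|_p\le K(3+2\ln(2Jn))\Phi^{1/p}+D^{1/p}$. A union bound over $j$ and~\eqref{eq:levels} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solver}]
Whether or not the instance is feasible, line~\ref{line:abort} and Lemma~\ref{lem:potentials} limit the number of penalty steps to
\[
1+\frac{2\Psi_{\max}}{\sigma^2}=O\Big(1+\frac{\beta D^{1-2/p}}{T^{2-2/p}}\Big)=O(\beta T).
\]
The last step uses $D^{1-2/p}\le T^{3-2/p}$, which is the definition of $\theta$. There are at most $T$ averaging steps.

On a feasible instance the output lies in $\cA$. Each $\Delta_t$ has $\En_{W_0}(\Delta_t)\le\Psi_{\max}$, so $\En_{W_0}(\bar\Delta)\le2(\beta+3)D$ by convexity. Lemma~\ref{lem:average} bounds $\|\bar\Delta\|_p$. Undoing the rescaling gives an $\alpha$-solution.
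\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} for $p>2$}\label{sec:proofmain}

We prove the stronger guarantee $f(X)\le(1+\eps)\OPT^p$. Let $D=\min\{n,d\}$. Use the rounding of Lemma~\ref{lem:lewis} if $d<n$, and the identity otherwise. Theorem~\ref{thm:solver} gives an $\Ot(1)$-solver that takes $\Ot(D^\theta)$ iterations. Here $s\le3$ for $p\ge3$, so the factor $2^{s/2}$ is bounded. By Theorem~\ref{thm:refine}, it remains to find a starting point $X_0$. Let $X^*$ be optimal.

If $p<6$, let $X_0$ minimize the Frobenius norm over $B+\cS$. Then $\|X_0\|_p\le\|X_0\|_2\le\|X^*\|_2\le\sqrt n\,\OPT$, so $f(X_0)\le n^3\OPT^p$.

If $p\ge6$, obtain $X_0$ recursively, by solving~\eqref{eq:main} with exponent $p/2$ to within a factor $2$ in the $(p/2)$-th power. Then
\[
f(X_0)\le\big(\|X_0\|_{p/2}^{p/2}\big)^2\le4\big(\|X^*\|_{p/2}^{p/2}\big)^2\le4n\,\OPT^p .
\]
The recursion has depth $O(\log p)$, and $\theta$ increases with $p$. So the total is $\Ot(pD^\theta\log\frac1\eps)$ iterations. \qed

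\section{Speedups via Inverse Maintenance}

In this section we count arithmetic operations. We charge $O(n^\omega)$ for diagonalizing an $n\times n$ matrix, and recall that $7/3\le\omega<3$ and $d\le n^2$.

\begin{theorem}\label{thm:time}
Let $\mathcal T=dn^\omega+n^2d^{\omega-1}+n^{\omega+1/3}$. A $(1+\eps)$-approximate solution of~\eqref{eq:main} can be found in expected time $\Ot(p\,\mathcal T\log\frac1\eps)$ for $2<p<\infty$, and $\Ot(\mathcal T/\eps)$ for $p=\infty$.
\end{theorem}

We run Algorithm~\ref{alg:inner} with $R=I$, $D=n$ and $\beta=1$, and make two changes. We set $T=\lceil8n^{1/3}\rceil$. In line~\ref{line:pen} we use the rank-one penalty $M=vv^\top$, where $v$ is a unit eigenvector of $|\Delta|$ for its largest eigenvalue. Put $\gamma=\omega-2\in[1/3,1)$.

\begin{lemma}\label{lem:ranks}
The modified algorithm is an $\Ot(1)$-solver and runs for $O(n^{1/3})$ iterations. The ranks $k$ of its updates to $W$ satisfy $\sum k=O(n)$ and $\mathbb E\sum k^\gamma=O(n^\gamma\log n)$.
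\end{lemma}

\begin{proof}
Since $W\succeq I$, any $\Delta$ that passes line~\ref{line:abort} has $\tr\Delta^2\le\Psi_{\max}=8n$. In a penalty step,
\[
8n\|\Delta\|_\infty^{p-2}\ge\|\Delta\|_p^p>nT^{p-1},\qquad\text{so}\qquad\|\Delta\|_\infty^{p-2}>T^{p-1}/8 .
\]
The right side is at least $T^{p-2}$. It is also at least $(8n^{1/p})^{p-2}$, because $(p-1)/3\ge(p-2)/p$ for every $p>0$. Hence~\eqref{eq:penalty} holds with $\lambda=\max\{T,8n^{1/p}\}$, and Lemmas~\ref{lem:potentials} and~\ref{lem:average} apply unchanged. There are $O(n/T^2)=O(n^{1/3})$ penalty steps, each of rank one.

Let $k_t=\sum_j\rank\Pi_{j,t}$. Here $w_j\ge1$, so the $t$-th averaging step raises $\Psi$ by at least $\rho_t^2k_t$. The last averaging step has $k_t\le n$. Every other one is followed by a passed test in line~\ref{line:abort}, so these steps satisfy $\sum\rho_t^2k_t\le8n$. This bounds $\sum k$. For the same steps, H\"older's inequality and $2\gamma/(1-\gamma)\ge1$ give
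\[
\sum k_t^\gamma\le\Big(\sum\rho_t^2k_t\Big)^\gamma\Big(\sum\rho_t^{-2\gamma/(1-\gamma)}\Big)^{1-\gamma}\le(8n)^\gamma\Big(1+\sum\frac1{\rho_t}\Big).
\]
Finally, $\mathbb E\sum_t1/\rho_t\le1+\ln T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:time}]
Consider one call to the solver. We maintain $H=H(W)$ and its inverse. Initially, $H$ is the Gram matrix of the $d$ matrices $W^{1/2}A_i$. Computing and inverting it costs $O(dn^\omega+n^2d^{\omega-1})$.

Given $H^{-1}$, an iteration finds $\Delta$ in time $O(dn^2)$. We keep an orthonormal basis adapted to the flag, so all the $L_{j,t}$ and $\Pi_{j,t}$ are found in time $O(n^\omega)$. Over $O(n^{1/3})$ iterations these costs sum to $O(\mathcal T)$.

Suppose $W$ grows by $UU^\top$, where $U$ is $n\times k$. Then $H$ grows by $Y^\top Y$, where $Y$ is the $nk\times d$ matrix whose $i$-th column lists the entries of $A_iU$. Computing $Y$ costs $O(dn^2k^\gamma)$. If $nk\le d$, we update $H$, and update $H^{-1}$ by the Woodbury identity, in time $O(d^2(nk)^\gamma)$. Otherwise we update $H$ and invert it again, in time $O(nk\,d^{\omega-1})$. By Lemma~\ref{lem:ranks}, the expected total is
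\[
O\big((dn^\omega+d^2n^{2\gamma})\log n+n^2d^{\omega-1}\big).
\]
Since $d\le n^2$, we have $d^2n^{2\gamma}\le n^2d^{\omega-1}$. So a call takes expected time $\Ot(\mathcal T)$.

The argument of Section~\ref{sec:proofmain} makes $\Ot(p\log\frac1\eps)$ calls. For $p=\infty$ we choose a finite exponent as in Section~\ref{sec:ends}.
\end{proof}

\section{Other Regression Formulations}\label{sec:other}

\subsection{The Range $1<p<2$}

As in~\cite{AKPS19}, we pass to the dual problem. Let $q=p/(p-1)>2$. In this subsection, $f$ and $\psi$ are defined with exponent $q$. The dual is
\begin{equation}\label{eq:dual}
\min\{\|Y\|_q:\ \ip BY=1,\ \ip{A_i}Y=0\text{ for all }i\}.
\end{equation}
This is an instance of~\eqref{eq:main}, and we solve it using the rounding $R=I$. Each least-squares problem now has at most $d+2$ linear constraints. The form $\En_W$ is diagonal on the entries of a matrix written in the eigenbasis of $W$. So Lagrange multipliers reduce each problem to a linear system of size at most $d+2$.

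Section~\ref{sec:proofmain} finds a feasible $Y$ whose value $f(Y)$ is within a factor $1+\delta$ of optimal, in $\Ot(q\,n^{\frac{q-2}{3q-2}}\log\frac1\delta)$ iterations. We have $\frac{q-2}{3q-2}=\frac{2-p}{2+p}$. The next lemma, with $\delta=\eps^2/(81n)$, therefore completes the proof of Theorem~\ref{thm:main}.

\begin{lemma}
Let $\delta\le1$, and let $X$ be the Frobenius projection of $\psi(Y)/f(Y)$ onto $B+\cS$. Then $\|X\|_p\le(1+9\sqrt{n\delta})\OPT$.
\end{lemma}

\begin{proof}
The statement is invariant under scaling $B$, so assume the optimum $Y^*$ of~\eqref{eq:dual} has $\|Y^*\|_q=1$. Put $X^*=\psi(Y^*)$. By optimality of $Y^*$, the matrix $X^*$ lies in the span of $B$ and $\cS$. Since $\ip{X^*}{Y^*}=1$, it lies in $B+\cS$. Every matrix in $B+\cS$ has inner product $1$ with $Y^*$, so H\"older's inequality gives $\OPT=\|X^*\|_p=1$.

The function $h(Z)=f(Z)-q\ip{X^*}Z$ has its global minimum at $Y^*$. As $\ip{X^*}Y=1$, we have $h(Y)-h(Y^*)\le\delta$. Let $\|Z\|_q=1$ and $t=\sqrt\delta/(2q)$. By~\eqref{eq:holder}, $\Lambda_Y(Z)\le\|Y\|_q^{q-2}\le2$. So Lemma~\ref{lem:local} gives
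\[
0\le h(Y-tZ)-h(Y^*)\le\delta-\tfrac{\sqrt\delta}2\ip{\psi(Y)-X^*}Z+2\delta+\delta .
\]
Maximizing over $Z$ yields $\|\psi(Y)-X^*\|_p\le8\sqrt\delta$. Hence $\|\psi(Y)/f(Y)-X^*\|_p\le9\sqrt\delta$. The projection does not increase the Frobenius distance to $X^*$, and $\|\cdot\|_2\le\|\cdot\|_p\le\sqrt n\,\|\cdot\|_2$. So $\|X-X^*\|_p\le9\sqrt{n\delta}$.
\end{proof}

\subsection{Spectral and Nuclear Norms}\label{sec:ends}

\begin{proof}[Proof of Theorem~\ref{thm:ends}]
Let $q=\max\{3,\,3\eps^{-1}\ln n\}$ and $q'=q/(q-1)$, so that $n^{1/q}\le e^{\eps/3}$. For every $X$,
\[
\|X\|_\infty\le\|X\|_q\le n^{1/q}\|X\|_\infty,\qquad\|X\|_{q'}\le\|X\|_1\le n^{1/q}\|X\|_{q'} .
\]
Apply Theorem~\ref{thm:main} with accuracy $\eps/3$, using exponent $q$ for the spectral norm and $q'$ for the nuclear norm.
\end{proof}

\subsection{Linear Matrix Inequalities and Rectangular Matrices}

\begin{corollary}\label{cor:lmi}
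Suppose we are given $\kappa\ge1$ such that some $X\in B+\cS$ satisfies $I\preceq X\preceq\kappa I$. Then we can find $X\in B+\cS$ with $X\succeq(1-\eps)I$ in $\Ot(\kappa\min\{n,d\}^{1/3}/\eps)$ iterations.
\end{corollary}

\begin{proof}
The minimum spectral norm over $B-\frac{\kappa+1}2I+\cS$ is at most $\frac{\kappa-1}2$. Theorem~\ref{thm:ends} with accuracy $\eps/\kappa$ finds a matrix there of norm at most $\frac{\kappa-1}2+\eps$. Add $\frac{\kappa+1}2I$ to it.
\end{proof}

For $n_1\times n_2$ matrices, replace each matrix $M$ by $\left(\begin{smallmatrix}0&M\\M^\top&0\end{smallmatrix}\right)$. This multiplies every Schatten $p$-norm by $2^{1/p}$. So Theorems~\ref{thm:main}, \ref{thm:ends} and~\ref{thm:time} hold for rectangular matrices, with $n=n_1+n_2$.

\appendix
\section{Missing Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:pinch}]
For part 1, let $(z_i,v_i)$ be the eigenpairs of $Z$. Then $|z_i|\le v_i^\top Yv_i$. Since $Y\succeq0$, Jensen's inequality gives $(v_i^\top Yv_i)^p\le v_i^\top Y^pv_i$. Sum over $i$.

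For part 2, consider the unitary matrix $U=\sum_je^{2\pi\mathrm ij/J}E_j$. Then
\[
L^2=\sum_jE_jZ^2E_j=\frac1J\sum_{k=0}^{J-1}U^kZ^2U^{-k}.
\]
The triangle inequality gives $\|L^2\|_{p/2}\le\|Z^2\|_{p/2}$. Keeping only the term $k=0$ gives $Z^2\preceq JL^2$. The square root is operator monotone, so $\pm Z\preceq|Z|\preceq\sqrt J\,L$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:comp}]
Lieb's theorem implies that $\mathbb E\tr\exp(H+Z)\le\tr\exp(H+\log\mathbb Ee^Z)$ for a fixed symmetric $H$ and a bounded random symmetric $Z$~\cite{Tro11}. Let $c=1-1/e$. Since $\Pi_t$ is a projection, $e^{-\Pi_t}=I-c\Pi_t$. Given the past, we therefore have
\[
\log\mathbb Ee^{-\Pi_t}=\log(I-c\bar\Pi_t)\preceq-c\bar\Pi_t .
\]
The trace exponential is monotone, so $\tr\exp\sum_{i\le t}(c\bar\Pi_i-\Pi_i)$ is a supermartingale with initial value $n$. By Markov's inequality, $\sum_t(c\bar\Pi_t-\Pi_t)\preceq\ln(n/\delta)I$ with probability at least $1-\delta$. Finally, $c>1/2$.
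\end{proof}

\begin{proof}[Proof of~\eqref{eq:dd} and~\eqref{eq:scalar}]
The upper bound in~\eqref{eq:dd} is the mean value theorem. The lower bound follows from the identity
\[
(\psi(a)-\psi(b))(a-b)=\tfrac12\big(|a|^{p-2}+|b|^{p-2}\big)(a-b)^2+\tfrac12\big(|a|^{p-2}-|b|^{p-2}\big)(a^2-b^2),
\]
whose last term is nonnegative.

Let $m$ denote the middle expression in~\eqref{eq:scalar}. Since $\max\{|a|,|b|\}\ge|a-b|/2$, the identity gives $(\psi(a)-\psi(b))(a-b)\ge2^{1-p}|a-b|^p$. Hence
\[
m=p\int_0^1\big(\psi(x+t\delta)-\psi(x)\big)\delta\,dt\ge2^{1-p}|\delta|^p\int_0^1p\,t^{p-1}dt=2^{1-p}|\delta|^p .
\]
In the other direction, Taylor's theorem gives $m\le\frac12p(p-1)(|x|+|\delta|)^{p-2}\delta^2$. If $|\delta|\le|x|/p$, then $(|x|+|\delta|)^{p-2}\le e|x|^{p-2}$, and $m\le2p(p-1)|x|^{p-2}\delta^2$. Otherwise $|x|+|\delta|\le2p|\delta|$, and $m\le(2p)^p|\delta|^p$.
\end{proof}

\end{document}
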